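\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,tikz-cd}
\usepackage[margin=1.33in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\id}{\mathrm{id}}

\title{On a converse to the surjectivity conjectures of Dupont and Monod}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kupers, Rudenko and Sierra showed that the continuous cohomology classes of a semisimple Lie group are bounded. We prove that an $S$-arithmetic group with an isotropic finite place, such as $\SL_n(\Z[1/p])$, has no other bounded real cohomology classes in any degree, and that the $\ell^1$-seminorm of each of its homology classes is determined by regulators. We prove the same for $\SL_n(\Z)$ in a quadratic range of degrees, and find all bounded classes of cocompact lattices in products of rank one groups.
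\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A class $a \in H^q(\Gamma;\R)$ is called \emph{bounded} if it has a bounded representing cocycle. Equivalently, it satisfies a Milnor--Wood inequality $|\langle a,z\rangle| \leq C\|z\|_1$ for $z \in H_q(\Gamma;\R)$, where $\|z\|_1$ is the infimum of the $\ell^1$-norms of cycles representing $z$. We ask which classes are bounded when $\Gamma$ is a lattice.

Throughout, $G = \prod_{v \in S} G_v$ is a finite product in which $G_v$ is the group of $k_v$-points of a connected, simply connected, almost $k_v$-simple algebraic group of $k_v$-rank $r_v \geq 1$, over a local field $k_v$ of characteristic zero. The product $G_\infty$ of the archimedean factors is a connected semisimple Lie group with finite centre. A lattice $\Gamma \subset G$ is \emph{irreducible} if it projects densely to every proper subproduct. The homomorphism $\Gamma \to G_\infty$ and the comparison maps form a commutative square
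\[\begin{tikzcd} H^*_{\bd,\cts}(G_\infty;\R) \rar \dar[swap]{(1)} & H^*_\bd(\Gamma;\R) \dar{(2)} \\
H^*_\cts(G_\infty;\R) \rar{(3)} & H^*(\Gamma;\R).\end{tikzcd}\]
Settling conjectures of Dupont \cite{Dupont} and Monod \cite{MonodICM}, Kupers, Rudenko and Sierra proved that (1) is onto \cite[Theorem A]{KRS}. So the image of (3) consists of bounded classes. Our main result says that for a large class of lattices there are no others. We write $\|\alpha\|_\infty$ for the infimum of the sup norms of the cocycles representing a continuous class $\alpha$.

\begin{atheorem}\label{thm:main}
Let $\Gamma \subset G$ be an irreducible lattice, not necessarily cocompact. Suppose that some factor of $G$ is nonarchimedean, or is $\SL_2(\R)$, or is $\SL_3(\R)$. Then in every degree $q$:
\begin{enumerate}[(a)]
\item The maps $(2)$ and $(3)$ have the same image in $H^q(\Gamma;\R)$.
\item Every $z \in H_q(\Gamma;\R)$ satisfies
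\[\|z\|_1 = \sup\big\{\langle \alpha|_\Gamma,z\rangle \;\big|\; \alpha \in H^q_\cts(G_\infty;\R),\ \|\alpha\|_\infty \leq 1\big\}.\]
\end{enumerate}
\end{atheorem}

By strong approximation, this covers all $S$-arithmetic subgroups of a simply connected almost simple group over a number field, as soon as $S$ contains one finite place at which the group is isotropic. The next two results concern lattices with no such factor.

\begin{atheorem}\label{thm:sln}
Let $n \geq 3$, let $\ell$ be the least prime dividing $n$, and put $\rho = \frac{n(n+1)}{4}\big(1-\frac{1}{\ell}\big)$. For a subgroup $\Gamma \subseteq \SL_n(\Z)$ of finite index, statements (a) and (b) hold in degrees $q<\rho$ and in degrees $q > \frac{n(n+1)}{2}-1-\rho$.
\end{atheorem}

Thus they always hold for $q<n(n+1)/8$, and if $n$ is prime only $(n+1)/2$ degrees are left undecided.

\begin{atheorem}\label{thm:rank-one}
Let $G = G_1 \times \cdots \times G_m$, where each $G_i$ is archimedean of real rank one with symmetric space $X_i$. Let $\Gamma \subset G$ be a torsion-free cocompact lattice, and let $\mathcal{H}^{d_1,\ldots,d_m}$ be the space of harmonic forms on $\Gamma \backslash (X_1 \times \cdots \times X_m)$ of degree $d_i$ in the direction of $X_i$. Then the bounded classes of $\Gamma$ form the direct sum of those $\mathcal{H}^{d_1,\ldots,d_m}$ for which no $d_i$ equals $1$.
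\end{atheorem}

\begin{remark*}\,
\begin{enumerate}[(i)]
\item The closest earlier result is due to Monod \cite{MonodVanishing,MonodFlatmates}. For $S$-arithmetic groups it identifies $H^q_\bd(\Gamma;\R)$ with $H^q_{\bd,\cts}(G_\infty;\R)$ when $q<2\sum_v r_v$. Together with \cite{KRS}, this gives (a) for $q<4n-4$ in the case of $\SL_n(\Z[1/p])$ and for $q<2n-2$ in the case of $\SL_n(\Z)$. For large $n$, the cuspidal cohomology of their congruence subgroups lies far above this range, near degree $n^2/4$. See \cite{BFG} for the cohomology of $S$-arithmetic groups.
\item Theorem \ref{thm:rank-one} shows that some hypothesis on the factors is needed in Theorem \ref{thm:main}. Its case $m=1$ is classical \cite{Gromov,InoueYano}. For boundedness in degrees near the dimension of a symmetric space of higher rank, see \cite{LafontWang}.
\item Our results concern the image of the comparison map and not its kernel. Already (1) need not be injective \cite{KRSinj}.
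\item We fall short of a complete converse to \cite{KRS}. We do not determine the bounded classes of a general lattice in a simple Lie group of higher rank, nor those of a Lie group made discrete.
\end{enumerate}
\end{remark*}

The proof of Theorem \ref{thm:main} runs as follows. A bounded cocycle on $\Gamma$ induces a bounded cocycle on $G$ with values in $L^2(\Gamma\backslash G)$. Its values on cycles depend only on its components in irreducible subrepresentations $\pi = \bigotimes_v \pi_v$, so no analysis of Eisenstein series is required. The main step is a K\"unneth formula for the \emph{image} of the comparison map (Proposition \ref{prop:kunneth}): the bounded classes with coefficients in $\pi$ are spanned by products of bounded classes with coefficients in the $\pi_v$. One factor without bounded classes therefore excludes them in all degrees, however large the other factors are. For the factors named in Theorem \ref{thm:main}, the cohomology of every nontrivial $\pi_v$ lies below twice the rank, where Monod's vanishing theorem applies.

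\subsection{Applications} Here are three special cases of Theorem \ref{thm:main}.
\begin{enumerate}[(i)]
\item The bounded classes of a finite index subgroup of $\SL_n(\Z[1/p])$ are spanned by products of Borel classes and, for even $n$, the Euler class. Their number is thus bounded independently of the subgroup.
\item For $\Gamma$ as in Theorem \ref{thm:main}, a class $z$ has $\|z\|_1=0$ if and only if all of its regulators $\langle \alpha|_\Gamma,z\rangle$ vanish. Here ``only if'' is \cite{KRS}.
\item Let $\Gamma$ be the group of $\Z[1/p]$-points of the spin group of a rational quadratic form of signature $(n,1)$, with $n \geq 4$. The $\ell^1$-seminorm vanishes on $H_q(\Gamma;\R)$ for $q \neq 0,n$. In degree $n$ it is the absolute value of the volume regulator divided by the norm of the hyperbolic volume class.
\end{enumerate}

\section{Continuous cohomology with unitary coefficients}

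This section reduces the theorems to a question about irreducible representations of the factors $G_v$. Our main reference for continuous cohomology is \cite{BW}.

\subsection{Cochains and cohomological representations}
Unitary representations are continuous and act on separable complex Hilbert spaces. For such a representation $V$, let $C^q(G;V)$ be the space of continuous equivariant maps $G^{q+1} \to V$ or, in inhomogeneous form, of all continuous maps $G^q \to V$. It is a Fr\'echet space for uniform convergence on compact sets. We call a cocycle \emph{negligible} if it is a limit of coboundaries, and we write
\[B^q(G;V) \subseteq H^q_\cts(G;V)\]
for the subspace of classes having a bounded representing cocycle.

Each irreducible unitary representation of $G$ is a Hilbert tensor product $\pi = \bigotimes_v \pi_v$ of irreducible ones. We use the following standard facts \cite[Chapters I, II, IX--XII]{BW}.

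\begin{theorem}\label{thm:standard}\,
\begin{enumerate}[(i)]
\item The cross product $\bigotimes_v H^*_\cts(G_v;\pi_v) \to H^*_\cts(G;\pi)$ is an isomorphism of finite-dimensional spaces. These spaces are nonzero for only finitely many $\pi$.
\item If $G_v$ is nonarchimedean, then $H^q_\cts(G_v;\pi_v)=0$ for $q>r_v$, and $H^q_\cts(G_v;\C)=0$ for $q>0$.
\item If $G_v$ is archimedean and its symmetric space has dimension $N$, then $H^q_\cts(G_v;\pi_v)$ and $H^{N-q}_\cts(G_v;\pi_v)$ have the same dimension. In particular the former vanishes for $q>N$.
\end{enumerate}
\end{theorem}

By (i) and the open mapping theorem, the coboundaries are closed in $C^q(G;\pi)$. By (i) and (ii), inflation $H^*_\cts(G_\infty;\R) \to H^*_\cts(G;\R)$ is an isomorphism, whose inverse is restriction.

We need two further results. The first is from \cite{Blanc}; see also \cite[III.2]{Guichardet}. The second is the unitary case of the main theorem of \cite{MonodVanishing}.

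\begin{theorem}[Blanc]\label{thm:blanc}
If $V = \int^\oplus V_x\,dx$ and $H^q_\cts(G;V_x)=0$ for almost every $x$, then every cocycle in $C^q(G;V)$ is negligible.
\end{theorem}

\begin{theorem}[Monod]\label{thm:monod}
If $V$ is a unitary representation of $G_v$ without nonzero invariant vectors, then $H^q_{\bd,\cts}(G_v;V)=0$ for $q<2r_v$.
\end{theorem}

The next lemma is a form of the well-known principle that reduced cohomology sees only the discrete spectrum; compare \cite{BorelGarland,BaderSauer}.

\begin{lemma}\label{lem:detect}
Let $c \in C^q(G;V)$ be a cocycle. If its orthogonal projection to each irreducible subrepresentation of $V$ is a coboundary, then $c$ is negligible.
\end{lemma}

\begin{proof}
Write $V = V' \oplus \widehat{\bigoplus}_j W_j$, where the $W_j$ are irreducible and $V'$ has no irreducible subrepresentation. Decompose $V'$ as a direct integral of irreducible representations. Since $G$ is of type I, each isomorphism class occurs on a null set. By Theorem \ref{thm:standard} (i), almost every integrand then has trivial cohomology. So the $V'$-component of $c$ is negligible by Theorem \ref{thm:blanc}.

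The other component is the pointwise limit of its projections to $W_1 \oplus \cdots \oplus W_j$, which are coboundaries. The convergence is uniform on compact sets by Dini's theorem.
\end{proof}

\subsection{A K\"unneth formula for bounded classes}
The following argument uses the shuffle product, as does Gromov's estimate for the simplicial volume of a product \cite{Gromov}.

\begin{proposition}\label{prop:kunneth}
For an irreducible unitary representation $\pi = \bigotimes_v \pi_v$, the cross product restricts to an isomorphism
\[\bigotimes_v B^*(G_v;\pi_v) \overset{\cong}{\longrightarrow} B^*(G;\pi).\]
\end{proposition}

\begin{proof}
By induction it is enough to treat a decomposition $G = G' \times G''$ with $\pi = \pi' \otimes \pi''$. Write $B' \subseteq H'$ for $B^*(G';\pi') \subseteq H^*_\cts(G';\pi')$, and similarly $B'' \subseteq H''$. We use inhomogeneous cochains. For $\alpha$ of degree $a$ and $\beta$ of degree $b$, and $x_i = (x_i',x_i'')$, the cross product is
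\begin{equation}\label{eqn:cross}
(\alpha \times \beta)(x_1,\ldots,x_{a+b}) = \alpha(x'_1,\ldots,x'_a) \otimes x''_1 \cdots x''_a\,\beta(x''_{a+1},\ldots,x''_{a+b}).
\end{equation}
It is bounded if $\alpha$ and $\beta$ are, so $B' \otimes B'' \subseteq B^*(G;\pi)$.

For the reverse inclusion, fix a degree $b$ and a linear functional on $H^b_\cts(G'';\pi'')$. We will realise contraction with this functional by a cochain map that preserves boundedness.

\smallskip

\noindent\emph{Step 1: Extending the functional.} The coboundaries are closed and of finite codimension in the cocycles. By the Hahn--Banach theorem, our functional is therefore induced by a continuous functional $\lambda$ on $C^b(G'';\pi'')$ that vanishes on coboundaries. Continuity means that there are a constant $C$ and a compact set $K \subseteq (G'')^b$ such that $|\lambda(\phi)| \leq C \sup_K \|\phi\|$.

For $u \in \pi'$, let $\iota_u \colon \pi \to \pi''$ be the operator $u' \otimes w \mapsto \langle u',u\rangle w$, which has norm $\|u\|$. The rule $\langle \Lambda\phi,u\rangle = \lambda(\iota_u \circ \phi)$ defines a linear map
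\[\Lambda \colon C^b(G'';\pi) \longrightarrow \pi' \qquad\text{with}\qquad \|\Lambda\phi\| \leq C\sup\nolimits_K\|\phi\|.\]
It commutes with the action of $G'$. It vanishes on $G''$-coboundaries, because $\iota_u$ is $G''$-equivariant.

\smallskip

\noindent\emph{Step 2: The slant product.} For $c \in C^{a+b}(G;\pi)$, $g_i \in G'$ and $h_j \in G''$, set
\[c^{a,b}(g_1,\ldots,g_a;h_1,\ldots,h_b) = \sum_{\sigma} \mathrm{sign}(\sigma)\, c\big(\sigma(g_1,\ldots,g_a,h_1,\ldots,h_b)\big),\]
where $\sigma$ runs over the $(a,b)$-shuffles. Let $d'$ and $d''$ be the differentials in the variables $g$ and $h$. Then
\[(dc)^{a+1,b} = d'c^{a,b}+(-1)^{a+1} d''c^{a+1,b-1},\]
because $G'$ and $G''$ commute, so that the terms in which some $g_i$ is multiplied with some $h_j$ cancel in pairs. Since $\Lambda \circ d''=0$, the formula
\[(c/\lambda)(g_1,\ldots,g_a) = \Lambda\big(c^{a,b}(g_1,\ldots,g_a;-)\big)\]
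commutes with differentials. The estimate of Step 1 shows that $c/\lambda$ is continuous and that
\[\|c/\lambda\|_\infty \leq C \tbinom{a+b}{a}\|c\|_\infty.\]
We have thus obtained a cochain map $C^{*+b}(G;\pi) \to C^*(G';\pi')$ taking bounded cochains to bounded cochains.

\smallskip

\noindent\emph{Step 3: Its effect on cohomology.} Let $\alpha$ and $\beta$ be normalised cocycles of any degrees, so that they vanish whenever an argument is the identity. By \eqref{eqn:cross}, $\alpha \times \beta$ vanishes on a shuffle unless its first $\deg \alpha$ entries are among the $g_i$ and the remaining ones are among the $h_j$. Hence $(\alpha \times \beta)/\lambda$ is $\lambda(\beta)\alpha$ if $\deg\beta=b$, and is zero otherwise.

So the slant product induces $\id \otimes \lambda$ on $H' \otimes H''$, and by Step 2 this map sends $B^*(G;\pi)$ into $B'$. As $b$ and the functional were arbitrary, $B^*(G;\pi) \subseteq B' \otimes H''$. Symmetrically $B^*(G;\pi) \subseteq H' \otimes B''$, and these two subspaces intersect in $B' \otimes B''$.
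\end{proof}

\subsection{Reduction to irreducible representations}\label{sec:reduction}
Let $\Gamma \subset G$ be any lattice. Put $V = L^2(\Gamma\backslash G)$, with $G$ acting by right translation. We now use homogeneous cochains, and make the maps in Shapiro's lemma explicit so that they apply when $\Gamma$ is not cocompact.

Let $F \colon G^{q+1} \to \R$ be a bounded continuous $\Gamma$-invariant cocycle. Then
\[c_F(g_0,\ldots,g_q)(\Gamma x) = F(xg_0,\ldots,xg_q)\]
is a bounded cocycle in $C^q(G;V)$; it is continuous by dominated convergence.

Every bounded cocycle $b$ on $\Gamma$ extends to such an $F$ with the same sup norm. Indeed, a partition of unity on $\Gamma\backslash G$ provides a continuous function $\chi \geq 0$ on $G$ with $\chi(e)=1$, such that the sum $\sum_\gamma \chi(\gamma^{-1}g)$ is locally finite and equal to $1$. We may then take
\[F(g_0,\ldots,g_q) = \sum_{\gamma_0,\ldots,\gamma_q \in \Gamma} \chi(\gamma_0^{-1}g_0)\cdots\chi(\gamma_q^{-1}g_q)\,b(\gamma_0,\ldots,\gamma_q).\]

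\begin{lemma}\label{lem:return}
If $c_F$ is negligible, then the restriction of $F$ to $\Gamma$ is a coboundary.
\end{lemma}

\begin{proof}
Fix continuous compactly supported probability densities $\varphi$ and $\psi$ on $G$. For $c \in C^q(G;V)$ define
\[r(c)(\gamma_0,\ldots,\gamma_q) = \int_{G^{q+1}}\int_G c(g_0,\ldots,g_q)(\Gamma x)\,\psi(x)\prod_{i=0}^q \varphi(\gamma_i^{-1}xg_i)\,dx\,dg_0\cdots dg_q.\]
All variables range over compact sets. By the Cauchy--Schwarz inequality, this number therefore depends continuously on $c$.

It does not depend on $\psi$. To see this, use the equivariance of $c$ and the unimodularity of $G$ to substitute $y=xg_0$ and $h_i=g_0^{-1}g_i$; then $\psi$ enters only through $\int \psi(yg_0^{-1})\,dg_0=1$. Translating all $\gamma_i$ by an element of $\Gamma$ has the same effect as translating $\psi$, so $r(c)$ is $\Gamma$-invariant. Finally $r$ commutes with differentials, because $\int\varphi(\gamma_i^{-1}xg_i)\,dg_i=1$.

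It follows that $r(c_F)$ is a pointwise limit of coboundaries. It thus vanishes on every cycle of $\Gamma$, and so is a coboundary. On the other hand,
\[r(c_F)(\gamma_0,\ldots,\gamma_q) = \int_{G^{q+1}} F(\gamma_0y_0,\ldots,\gamma_qy_q)\prod_i\varphi(y_i)\,dy_0\cdots dy_q.\]
By the cocycle identity for $F$, this differs from $F|_\Gamma$ by the coboundary, up to sign, of the invariant cochain
\[(\gamma_0,\ldots,\gamma_{q-1}) \longmapsto \sum_{j=0}^{q-1}(-1)^j\int F(\gamma_0,\ldots,\gamma_j,\gamma_jy_j,\ldots,\gamma_{q-1}y_{q-1})\prod_{i \geq j}\varphi(y_i)\,dy_i.\qedhere\]
\end{proof}

\begin{proposition}\label{prop:reduction}
Fix a degree $q$. Suppose that $B^q(G;\pi)=0$ for every nontrivial irreducible subrepresentation $\pi \subset L^2(\Gamma\backslash G)$. Then statements (a) and (b) of Theorem \ref{thm:main} hold for $\Gamma$ in degree $q$.
\end{proposition}

\begin{proof}
Let $b$ be a bounded $q$-cocycle on $\Gamma$, and extend it to $F$ as above. Integrating against the invariant probability measure gives a continuous $G$-invariant cocycle
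\[t(g_0,\ldots,g_q) = \int_{\Gamma\backslash G}F(xg_0,\ldots,xg_q)\,dx \qquad\text{with}\qquad \|t\|_\infty \leq \|b\|_\infty.\]
The bounded cocycle $c_{F-t}$ takes values in the orthogonal complement of the constants. Its projection to the trivial subrepresentation is zero. Its projection to any other irreducible subrepresentation $\pi$ has class in $B^q(G;\pi)=0$. Lemma \ref{lem:detect} shows that $c_{F-t}$ is negligible, and Lemma \ref{lem:return} then gives $[b]=[t|_\Gamma]$.

The class $[t]$ is inflated from $\alpha=[t|_{G_\infty}]$. We conclude that
\begin{equation}\label{eqn:transfer}
[b]=\alpha|_\Gamma \qquad\text{for some $\alpha \in H^q_\cts(G_\infty;\R)$ with $\|\alpha\|_\infty \leq \|b\|_\infty$.}
\end{equation}
So every bounded class comes from $G_\infty$. The converse is \cite[Theorem A]{KRS}, and (a) follows.

By the Hahn--Banach theorem, $\|z\|_1$ is the supremum of $\langle [b],z\rangle$ over all cocycles $b$ with $\|b\|_\infty \leq 1$. With \eqref{eqn:transfer} this gives ``$\leq$'' in (b). The other inequality holds because restriction does not increase sup norms.
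\end{proof}

\section{The proof of Theorem \ref{thm:main}}

We first record what the factors named in the theorem have in common.

\begin{lemma}\label{lem:local}
Suppose that $G_v$ is nonarchimedean, $\SL_2(\R)$ or $\SL_3(\R)$. Then $B^*(G_v;\pi_v)=0$ for every nontrivial irreducible unitary representation $\pi_v$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:monod} deals with degrees $q<2r_v$. We check that $H^q_\cts(G_v;\pi_v)$ itself vanishes for $q \geq 2r_v$.

In the nonarchimedean case this follows from Theorem \ref{thm:standard} (ii), as $2r_v>r_v$. In the other two cases we use Theorem \ref{thm:standard} (iii). For $\SL_2(\R)$ we have $2r_v=N=2$, and degree $2$ is dual to degree $0$, where $\pi_v$ has no cohomology. For $\SL_3(\R)$ we have $2r_v=4$ and $N=5$, and degrees $5$ and $4$ are dual to degrees $0$ and $1$. Here the first cohomology vanishes as well, by Kazhdan's property (T) and the Delorme--Guichardet theorem.
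\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G_v$ be a factor as in Lemma \ref{lem:local}, and write $G=G_v \times G''$. A $G_v$-invariant vector of $L^2(\Gamma\backslash G)$ lifts to a locally integrable function on $G''$ that is invariant under the image of $\Gamma$. This image is dense, so the function is constant.

Hence every nontrivial irreducible $\pi \subset L^2(\Gamma\backslash G)$ has nontrivial component $\pi_v$. Lemma \ref{lem:local} gives $B^*(G_v;\pi_v)=0$, and then $B^*(G;\pi)=0$ in all degrees by Proposition \ref{prop:kunneth}. Now apply Proposition \ref{prop:reduction}.
\end{proof}

\section{The proof of Theorem \ref{thm:sln}}

For $G=\SL_n(\R)$ we verify the hypothesis of Proposition \ref{prop:reduction} by locating the cohomology of the discrete spectrum. This use of the classification of the discrete spectrum is familiar; compare \cite{Clozel}.

\begin{lemma}\label{lem:degrees}
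Let $\Gamma$ and $\rho$ be as in Theorem \ref{thm:sln}, and let $\pi \subset L^2(\Gamma\backslash\SL_n(\R))$ be nontrivial and irreducible. Then $H^q_\cts(\SL_n(\R);\pi)=0$ for $q<\rho$.
\end{lemma}

\begin{proof}
We may assume that $\pi$ has nonzero cohomology. Since $n \geq 3$, the group $\Gamma$ is a congruence subgroup \cite{BLS}. So $\pi$ occurs in the restriction of $\Pi_\infty$ for some irreducible subrepresentation $\Pi$ of $L^2(\GL_n(\Q)\R_{>0}\backslash\GL_n(\A))$.

By M{\oe}glin and Waldspurger \cite{MW}, there are a factorisation $n=md$ and a unitary cuspidal representation $\sigma$ of $\GL_m(\A)$ such that $\Pi$ is the Speh representation $u(\sigma,d)$. This is the irreducible quotient of the parabolically induced representation
\[\sigma|{\det}|^{(d-1)/2} \times \sigma|{\det}|^{(d-3)/2} \times \cdots \times \sigma|{\det}|^{(1-d)/2}.\]
If $m=1$ it is a character, which is excluded as $\pi$ is nontrivial. Therefore $d \leq n/\ell$.

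The component $\sigma_\infty$ is unitary and generic. It is thus induced from representations $\delta_i|{\det}|^{s_i}$, where $-\frac12<s_i<\frac12$ and each $\delta_i$ is a unitary character of $\GL_1(\R)$ or a discrete series representation of $\GL_2(\R)$. Moreover, $\Pi_\infty$ is induced from the $u(\delta_i,d)|{\det}|^{s_i}$; see \cite{BR}.

By Wigner's lemma, $\Pi_\infty$ has the infinitesimal character of the trivial representation. Its entries lie in $\frac12\Z$, so every $s_i$ is zero and every $\delta_i$ is trivial on positive scalars. Its entries are distinct, so at most one $\delta_i$ is a character.

By Speh's description of the cohomological representations of $\GL_n(\R)$ \cite{Speh}, $\pi$ is then a module $A_{\mathfrak q}$ whose Levi subgroup, viewed in $\GL_n(\R)$, is
\[L=\GL_d(\C)^j \times \GL_{d_0}(\R), \qquad d_0 \in \{0,d\}, \quad 2jd+d_0=n.\]
By Vogan and Zuckerman \cite{VZ}, its cohomology vanishes below half the codimension of the symmetric space of $L$ in that of $\GL_n(\R)$. This number is
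\[\frac12\Big(\frac{n(n+1)}{2}-jd^2-\frac{d_0(d_0+1)}{2}\Big) = \frac{n(n+1)-nd-d_0}{4} \geq \frac{(n+1)(n-d)}{4} \geq \rho.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sln}]
The symmetric space of $\SL_n(\R)$ has dimension $N=\frac{n(n+1)}{2}-1$. By Lemma \ref{lem:degrees} and Theorem \ref{thm:standard} (iii), a nontrivial irreducible subrepresentation of $L^2(\Gamma\backslash\SL_n(\R))$ has no cohomology in degrees $q<\rho$ or $q>N-\rho$. Proposition \ref{prop:reduction} applies in these degrees.
\end{proof}

\section{The proof of Theorem \ref{thm:rank-one}}

Put $X=X_1 \times \cdots \times X_m$ and $M=\Gamma\backslash X$. The Laplacian preserves multidegrees, so $H^*(\Gamma;\R)=H^*(M;\R)$ is the direct sum of the spaces $\mathcal H^{d_1,\ldots,d_m}$.

Shapiro's lemma and Matsushima's formula identify $H^*(\Gamma;\C)$ with the sum of the spaces $H^*_\cts(G;\pi)$, over the summands in a decomposition of $L^2(\Gamma\backslash G)$ into irreducible representations \cite[Chapter VII]{BW}. In the notation of Section \ref{sec:reduction}, the components of a bounded class $[b]$ are the classes of the projections of $c_F$. Under this identification,
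\[\mathcal H^{d_1,\ldots,d_m} \otimes \C = \bigoplus_\pi\ \bigotimes_{i=1}^m H^{d_i}_\cts(G_i;\pi_i).\]

\begin{proof}[Proof of Theorem \ref{thm:rank-one}]
We have $B^1(G_i;\pi_i)=0$ for every $\pi_i$, because an affine isometric action on a Hilbert space with a bounded orbit has a fixed point. The components of a bounded class lie in the spaces $B^*(G;\pi)$. By Proposition \ref{prop:kunneth}, they have no part of a multidegree in which some $d_i$ equals $1$.

Conversely, let $\omega \in \mathcal H^{d_1,\ldots,d_m}$ with all $d_i \neq 1$, and put $q=\sum_i d_i$. For points of $X$, let $\Delta_i(x_0,\ldots,x_d)$ be the geodesic simplex on their projections to $X_i$, defined by iterated coning. The Alexander--Whitney formula
\[(x_0,\ldots,x_q) \longmapsto \sum_{0=j_0 \leq j_1 \leq \cdots \leq j_m=q} \Delta_1(x_{j_0},\ldots,x_{j_1}) \times \cdots \times \Delta_m(x_{j_{m-1}},\ldots,x_{j_m})\]
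defines an equivariant chain map to smooth singular chains of $X$, once the products are triangulated by shuffles. Restrict it to a $\Gamma$-orbit and integrate the lift of $\omega$. The result is a cocycle on $\Gamma$ representing $[\omega]$.

Only the term with $j_i-j_{i-1}=d_i$ for all $i$ contributes. Its integral is at most $\sup_M|\omega|$ times the product of the volumes of the $\Delta_i$. If $d_i=0$, the simplex is a point. If $d_i \geq 2$, its volume is bounded independently of its vertices, because the sectional curvature of $X_i$ is bounded above by a negative constant \cite{InoueYano}. So the cocycle is bounded.
\end{proof}

\begin{thebibliography}{KRS26b}

\bibitem[BS23]{BaderSauer} U.~Bader and R.~Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem[BR10]{BR} A.~I.~Badulescu and D.~Renard, \emph{Unitary dual of $\GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. \textbf{146} (2010), 1115--1164.

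\bibitem[BLS64]{BLS} H.~Bass, M.~Lazard, and J.-P.~Serre, \emph{Sous-groupes d'indice fini dans $\SL(n,\Z)$}, Bull. Amer. Math. Soc. \textbf{70} (1964), 385--392.

\bibitem[Bla79]{Blanc} P.~Blanc, \emph{Sur la cohomologie continue des groupes localement compacts}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 137--168.

\bibitem[BFG94]{BFG} D.~Blasius, J.~Franke, and F.~Grunewald, \emph{Cohomology of $S$-arithmetic subgroups in the number field case}, Invent. Math. \textbf{116} (1994), 75--93.

\bibitem[BG83]{BorelGarland} A.~Borel and H.~Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Amer. J. Math. \textbf{105} (1983), 309--335.

\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.

\bibitem[Clo93]{Clozel} L.~Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993), 757--795.

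\bibitem[Dup79]{Dupont} J.~L.~Dupont, \emph{Bounds for characteristic numbers of flat bundles}, Algebraic topology, Aarhus 1978, Lecture Notes in Math. 763, Springer, 1979, 109--119.

\bibitem[Gro82]{Gromov} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES \textbf{56} (1982), 5--99.

\bibitem[Gui80]{Guichardet} A.~Guichardet, \emph{Cohomologie des groupes topologiques et des alg\`ebres de Lie}, CEDIC, Paris, 1980.

\bibitem[IY82]{InoueYano} H.~Inoue and K.~Yano, \emph{The Gromov invariant of negatively curved manifolds}, Topology \textbf{21} (1982), 83--89.

\bibitem[KRS26a]{KRS} A.~Kupers, D.~Rudenko, and I.~Sierra, \emph{On the surjectivity conjectures of Dupont and Monod}, arXiv:2609.03963.

\bibitem[KRS26b]{KRSinj} A.~Kupers, D.~Rudenko, and I.~Sierra, \emph{On the injectivity conjecture of Monod}, arXiv:2612.22720.

\bibitem[LW19]{LafontWang} J.-F.~Lafont and S.~Wang, \emph{Barycentric straightening and bounded cohomology}, J. Eur. Math. Soc. \textbf{21} (2019), 381--403.

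\bibitem[MW89]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

\bibitem[Mon06]{MonodICM} N.~Monod, \emph{An invitation to bounded cohomology}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006, 1183--1211.

\bibitem[Mon10]{MonodVanishing} N.~Monod, \emph{On the bounded cohomology of semi-simple groups, $S$-arithmetic groups and products}, J. Reine Angew. Math. \textbf{640} (2010), 167--202.

\bibitem[Mon24]{MonodFlatmates} N.~Monod, \emph{Flatmates and the bounded cohomology of algebraic groups}, arXiv:2407.01709.

\bibitem[Spe83]{Speh} B.~Speh, \emph{Unitary representations of $\GL(n,\R)$ with non-trivial $(\mathfrak g,K)$-cohomology}, Invent. Math. \textbf{71} (1983), 443--465.

\bibitem[VZ84]{VZ} D.~A.~Vogan and G.~J.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984), 51--90.

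\end{thebibliography}

\end{document}
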